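\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=(\arabic*)}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\LC}{\mathsf{C}}
\newcommand{\wt}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Aut}{Aut}

\title{A Tight Exponential Lower Bound for Deep Weisfeiler-Leman}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deep Weisfeiler-Leman (DeepWL) is a general framework for combinatorial graph isomorphism tests. Its algorithms alternate Weisfeiler-Leman refinement with the creation and contraction of vertices. In polynomial time they have exactly the power of Choiceless Polynomial Time with counting (CPT), and they distinguish the Cai-F\"urer-Immerman graphs, on which the Weisfeiler-Leman algorithm needs linear dimension.

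We prove that the complexity of graph isomorphism on $n$ vertices is $2^{\Theta(n)}$, both for DeepWL and for choiceless programs with counting. The lower bound holds for graphs of degree at most $4$ with color classes of size at most $8$. It extends to linear equations over $\FF$ and to 3-SAT.

The proof builds graphs with a non-abelian automorphism group on top of a left-right Cayley complex. Expansion of the complex forces every object with a small orbit that arises in a computation to depend on few edges.

The color class size is optimal: CPT canonizes all graphs with color classes of size at most $7$. Hence CPT captures polynomial time on graphs of color class size at most $q$ if and only if $q\leq 7$.
\end{abstract}

\section{Introduction}

How far can purely combinatorial methods go in deciding graph isomorphism? For the Weisfeiler-Leman (WL) algorithm the answer is known up to a constant factor. Cai, F\"urer, and Immerman~\cite{CFI92} showed that dimension $\Omega(n)$ is necessary on graphs with $n$ vertices. Schneider and Schweitzer~\cite{SS24} place the worst case between $0.0105\,n-o(n)$ and $0.15\,n+o(n)$; see also Kiefer and Neuen~\cite{KN24}.

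The Cai-F\"urer-Immerman (CFI) graphs are not a barrier for combinatorial methods in general. The Deep Weisfeiler-Leman framework (DeepWL) of Grohe, Schweitzer, and Wiebking~\cite{GSW21} lets an algorithm add vertices for pairs, contract components, and refine again, in any order and to any depth. In polynomial time it is equivalent to Choiceless Polynomial Time with counting (CPT), the model of symmetry-preserving computation due to Blass, Gurevich, and Shelah~\cite{BGS99}. By a theorem of Dawar, Richerby, and Rossman~\cite{DRR08}, these models distinguish the CFI graphs in polynomial time. Schneider and Schweitzer~\cite{SS24} accordingly single out the power of DeepWL for graph isomorphism as a question for further work.

A recent preprint of OpenAI~\cite{Ope26} proves that CPT does not capture polynomial time. It exhibits non-isomorphic structures that CPT cannot distinguish, so DeepWL needs superpolynomial time for isomorphism. However, those structures are built on a three-dimensional grid and have treewidth $O(n^{2/3})$. The ordinary WL-algorithm therefore distinguishes them in time $2^{O(n^{2/3}\log n)}$. This leaves open whether choiceless algorithms decide isomorphism in subexponential time. Group-theoretic algorithms have done so since the early 1980s~\cite{Bab81} and now run in quasi-polynomial time~\cite{Bab16}.

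\paragraph*{Contributions.}
We show that DeepWL needs time $2^{\Omega(n)}$ to decide isomorphism of $n$-vertex graphs, and so does every choiceless program with counting (Corollary~\ref{cor:main}). The hard instances are explicit, have maximum degree $4$, and have ordered color classes of size at most $8$. The same bound holds for linear equations over $\FF$ with three variables each and for 3-SAT. In particular, the Exponential Time Hypothesis holds unconditionally for choiceless algorithms.

These statements follow from a trade-off (Theorem~\ref{thm:main}). Suppose that a computation repeatedly replaces its current structure by one that is definable from it in counting logic with $k$ variables, and that it never creates an orbit with more than $M$ elements. If it distinguishes our two graphs, then
\[
k\cdot\log M=\Omega(n).
\]
The number of steps and the length of the formulas are unrestricted. With no steps at all, this is the linear lower bound on the WL-dimension.

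Both the exponent and the color class size are optimal. Time $2^{O(n)}$ suffices for all graphs (Theorem~\ref{thm:upper}), and CPT canonizes all graphs with color classes of size at most $7$ (Theorem~\ref{thm:seven}). Thus the choiceless complexity of isomorphism jumps from polynomial to $2^{\Theta(n)}$ between sizes $7$ and $8$. This also determines for which color class sizes CPT captures polynomial time on graphs, a problem studied in~\cite{AGGP14,LS21}.

\paragraph*{Techniques.}
Lower bounds for choiceless computation rest on \emph{supports}, which are small parts of the input that determine how automorphisms act on a computed object~\cite{BGS99,DRR08}. We take one central idea from~\cite{Ope26}. If the boundaries of the faces of a complex act as commutators of automorphisms, then a small orbit yields a sparse matrix of low rank, and hence a cochain that is inconsistent on few faces. To obtain a support, one then has to make this cochain sparse.

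An exponential bound requires that each step lose only a constant factor. We achieve this in three ways. First, we bound supports along the computation. One step multiplies their size by at most $k$, so we only ever meet cochains that vanish on most edges. Second, for such cochains we prove a linear isoperimetric inequality in left-right Cayley complexes, with coefficients in an arbitrary vector space over $\FF$. Third, we compare the computations on the two graphs by an invariant that is restored without loss after every step.

To reach color class size $8$, we use a new variant of the CFI-construction. Each gadget is doubled, and neighboring gadgets are joined by $8$-cycles. For size at most $7$, we show that local consistency reduces isomorphism to one linear system over $\FF$, of a kind that CPT can solve.

\paragraph*{Structure.}
Section~\ref{sec:prelim} fixes the models of computation, and Section~\ref{sec:outline} outlines the lower bound. The complex and the graphs are constructed in Sections~\ref{sec:complex} and~\ref{sec:graphs}. Section~\ref{sec:supports} bounds supports, Section~\ref{sec:corr} compares computations, and Section~\ref{sec:main} derives the main theorem. Sections~\ref{sec:small} and~\ref{sec:upper} contain the two algorithms and can be read independently of the lower bound.

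\paragraph*{Related Work.}
Before~\cite{Ope26}, lower bounds for CPT with counting were established for sets of small rank~\cite{DRR08}, for function problems~\cite{Ros10}, and for related symmetric circuits~\cite{Pag23}. On the positive side, CPT canonizes structures with bounded abelian color classes~\cite{AGGP14} and graphs with bounded dihedral or cyclic color classes~\cite{LS21}. Coherent configurations with small fibers are analyzed in~\cite{FKV21,SS24}. Neuen and Schweitzer~\cite{NS18} proved an exponential lower bound for individualization-refinement algorithms. The view of choiceless computation as iterated interpretation is due to Gr\"adel, Pakusa, Schalth\"ofer, and Kaiser~\cite{GPSK15}.

Left-right Cayley complexes come from the construction of good codes~\cite{DELLM22,PK22}, and we use the four-partite form described in~\cite{LZ22}. Expansion of small cochains is a familiar theme in that area~\cite{KKL16,HL22}. Lemma~\ref{lem:cob} is a variant for which we give a short direct proof. The general upper bound follows the approach of Goldberg~\cite{Gol83} and Corneil and Goldberg~\cite{CG84}. We include a proof to confirm that it needs no choices.

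\paragraph*{Future Work.}
We have not optimized the constants in the exponents, and they are far apart. Our graphs differ from the CFI graphs, so the proof does not decide whether CPT defines the CFI query on unordered base graphs. It would also be interesting to know whether our graphs are hard for the symmetric ideal proof system of~\cite{DGKP25}.

\section{Preliminaries}
\label{sec:prelim}

Structures are finite, non-empty, and relational. Logarithms have base $2$. We identify sets with their characteristic vectors over $\FF$.

\paragraph{Graphs.}
A \emph{colored graph} is an undirected graph with a total preorder on its vertices. The equivalence classes of the preorder are the \emph{color classes}, and an isomorphism maps the $i$-th class to the $i$-th class. A pair of graphs is presented as their disjoint union with the first graph marked. For a set $t$ of edges, $\partial t$ is the set of vertices of odd degree in $t$. The \emph{cycle space} of a graph is the kernel of $\partial$.

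\paragraph{Counting logic.}
The logic $\LC^k$ is first-order logic with $k$ variables and quantifiers $\exists^{\geq m}$. Two structures, or two tuples of length at most $k$, are \emph{$\LC^k$-equivalent} if they satisfy the same $\LC^k$-formulas. The $k$-dimensional WL-algorithm distinguishes two graphs exactly if they are not $\LC^{k+1}$-equivalent~\cite{CFI92}.

\paragraph{Coherent configurations.}
A \emph{coherent configuration} on a set $\Omega$ is a partition of $\Omega^2$ into \emph{basis relations} with three properties~\cite{CP19}. The diagonal is a union of basis relations. The transpose of a basis relation is a basis relation. For basis relations $A,A'$, the number of $u$ with $(v,u)\in A$ and $(u,w)\in A'$ depends only on the basis relation containing $(v,w)$. The diagonal basis relations partition $\Omega$ into \emph{fibers}. We write $vA=\{w\mid (v,w)\in A\}$. The \emph{coherent closure} of a binary structure is the coarsest coherent configuration refining it. It is computed by the $2$-dimensional WL-algorithm, and its basis relations are the $\LC^3$-equivalence classes of pairs.

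\paragraph{Deep Weisfeiler-Leman.}
A DeepWL-algorithm~\cite{GSW21} is a Turing machine that maintains a binary structure, initially the input. It sees only the \emph{sketch} of this structure. The sketch lists canonical names for the basis relations of the coherent closure, their intersection numbers in unary, and their inclusions in the relations of the structure. The machine can change the structure in four ways.
\begin{itemize}
\item \texttt{addPair} adds a marked vertex for each pair in a chosen relation or basis relation and joins it to the two entries of the pair.
\item \texttt{contract} contracts each strongly connected component of a chosen relation or basis relation to a marked vertex, which inherits the relations of its members.
\item \texttt{create} adds a union of basis relations as a new relation.
\item \texttt{forget} deletes a relation.
\end{itemize}
After each operation the new sketch is written to a tape, and this counts towards the running time. In particular, the running time bounds the size of every structure that occurs.

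\paragraph{Choiceless computation.}
A \emph{choiceless program}~\cite{BGS99} computes with hereditarily finite sets over the input elements, using comprehension, basic set operations, cardinality, and iteration. It runs in time $T(n)$ if, on inputs with at most $n$ elements, both the number of steps and the number of sets it uses are at most $T(n)$. CPT is the case of polynomial $T$. It can carry out any polynomial-time computation on ordered data. For fixed $k$ it defines $\LC^k$-equivalence and a linear order on the equivalence classes, since fixed-point logic with counting does so~\cite{Ott97}. We use two further results.

\begin{theorem}[\cite{GSW21}]
\label{thm:gsw}
A property of binary structures over a fixed vocabulary is definable in CPT if and only if a polynomial-time DeepWL-algorithm decides it.
\end{theorem}

\begin{theorem}[\cite{AGGP14}]
\label{thm:aggp}
Over any fixed vocabulary, CPT defines every isomorphism-invariant polynomial-time property of structures carrying a total preorder whose classes have size at most $2$.
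\end{theorem}

To \emph{pad} a structure means to add marked isolated elements. A choiceless program with running time $T(n)$ becomes a CPT program on inputs padded with at least $T(n)$ elements. By Theorem~\ref{thm:gsw}, DeepWL then solves the same problem in time polynomial in the size of the padded input.

\paragraph{Interpretations.}
Let $k\geq2$. A \emph{$k$-interpretation} $I$ consists of a finite set $J$ of \emph{tags}, a dimension $d\geq1$, and $\LC^k$-formulas
\[
\psi^{\mathrm{dom}}_{j}(\bar x),\qquad \psi^{=}_{j_1,j_2}(\bar x_1,\bar x_2),\qquad \psi^{R}_{j_1,\dots,j_r}(\bar x_1,\dots,\bar x_r)
\]
for all tags and all relation symbols $R$ of the target vocabulary, where $r$ is the arity of $R$. The tuples of variables have length $d$, and we require $2d\leq k$ and $rd\leq k$. In a structure $\fA$, consider the \emph{tagged tuples} $(j,\bar a)$ with $\fA\models\psi^{\mathrm{dom}}_j(\bar a)$. We call $I$ \emph{applicable} to $\fA$ if the formulas $\psi^=$ define an equivalence relation on them that is respected by the relations defined by the formulas $\psi^R$. The quotient structure is then denoted by $I(\fA)$.

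Maps act on tagged tuples entrywise and keep the tag. Thus a group acting on $\fA$ by automorphisms also acts on $I(\fA)$ by automorphisms. There is no bound on $|J|$. For example, a $2$-interpretation can add a disjoint copy of any fixed binary structure, using one tag for each new element. The group fixes these elements.

\begin{lemma}
\label{lem:dwl}
Let $\fA$ and $\fA'$ be $\LC^3$-equivalent binary structures. Then they have the same sketch, and every DeepWL operation changes both by the same $4$-interpretation.
\end{lemma}
\begin{proof}
The same $\LC^3$-classes of pairs occur in both structures, with the same intersection numbers and inclusions. So the sketches agree, and equally named basis relations are defined by a common $\LC^3$-formula. This settles \texttt{create} and \texttt{forget}. For \texttt{addPair}, take $d=2$, one tag for the old vertices represented as pairs $(a,a)$, and one tag for the new vertices. For \texttt{contract}, take $d=1$. On two given finite structures, reachability along a $\LC^3$-definable relation is $\LC^3$-definable, and the inherited relations are definable with four variables.
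\end{proof}

\section{Outline of the Proof for the Lower Bound}
\label{sec:outline}

\paragraph{The instances (Sections~\ref{sec:complex} and~\ref{sec:graphs}).}
We start with an expander $X$ of bounded degree in which many $4$-cycles are designated as squares. From it we build graphs $G_0$ and $G_1$ that differ in the parity of one gadget. As in the CFI-construction, the cycle space $Z$ of $X$ acts on $G_0$. In addition, every square and every vertex of $X$ gives an automorphism. Two of these commute unless the vertex lies on the square, and the four commutators belonging to a square multiply to its boundary.

\paragraph{A gap in the support sizes (Section~\ref{sec:supports}).}
A set of edges supports an object if the object is fixed by all elements of $Z$ that avoid those edges. For some constant $\epsilon>0$ we prove the following.
\begin{center}
An object with a support of size at most $\epsilon n$ and an orbit of size at most $M$\\ has a support of size $O(\log M)$. (See Lemma~\ref{lem:support}.)
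\end{center}
A $k$-interpretation raises support sizes from $O(\log M)$ to $O(k\log M)$. If this is below $\epsilon n$, the lemma brings them back to $O(\log M)$. So supports stay small however long the computation runs.

\paragraph{Comparing the computations (Sections~\ref{sec:corr} and~\ref{sec:main}).}
Given a few small supports, we move the parity defect of $G_1$ into the large component that remains when their edges are deleted. This matches the supported objects over $G_0$ with objects over $G_1$. The matchings are compatible enough to preserve counting formulas, and they pass from each stage of the computation to the next.

\section{An expanding square complex}
\label{sec:complex}

Fix a prime $p>4096$ with $p\equiv1\pmod 4$, and set $D\coloneqq p+1$. Let $q\equiv1\pmod{4p}$ be a prime, let $Q\coloneqq\mathrm{PSL}_2(q)$, and set $N\coloneqq|Q|$. Lubotzky, Phillips, and Sarnak~\cite{LPS88} construct a set $\Sigma=\Sigma^{-1}\subseteq Q$ of size $D$ such that the adjacency operator of the Cayley graph has norm at most $2\sqrt p\leq D/32$ on the functions with sum zero. We treat $D$ as a constant and let $N$ grow.

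The graph $X=(V,E)$ has vertex set $V\coloneqq Q\times\{0,1\}^2$. For $g\in Q$, $a,b\in\Sigma$, and $i\in\{0,1\}$, it has a \emph{horizontal} edge between $(g,0,i)$ and $(ag,1,i)$ and a \emph{vertical} edge between $(g,i,0)$ and $(gb,i,1)$. The set $F$ of \emph{squares} consists of the $4$-cycles
\[
(g,0,0),\ (ag,1,0),\ (agb,1,1),\ (gb,0,1).
\]
Every vertex lies on $D$ horizontal and $D$ vertical edges. Each of the $D^2$ pairs of a horizontal and a vertical edge at a vertex lies in exactly one square. Every edge lies in $D$ squares.

\begin{lemma}
\label{lem:exp}
Let $Y\subseteq V$ and $S\subseteq E$.
\begin{enumerate}
\item If $|Y|\leq N/32$, then $Y$ spans at most $D|Y|/16$ edges.
\item If $|S|\leq N/32$, then at most $D|S|/32$ squares have two opposite edges in $S$.
\item The graph $X$ is connected. If $|S|<N$, then $X-S$ has a component containing more than half of the vertices.
\end{enumerate}
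\end{lemma}
\begin{proof}
Let $P,P'\subseteq Q$ have size at most $N/32$. By the expander mixing lemma, the number of pairs $(g,a)\in P\times\Sigma$ with $ag\in P'$ is at most
\[
\frac{D|P||P'|}{N}+\frac{D}{32}\sqrt{|P||P'|}\leq\frac{D}{16}\sqrt{|P||P'|}\leq\frac D{32}\,(|P|+|P'|).
\]
Inversion gives the same bound for right multiplication. Applying it to the four pairs of adjacent parts $Q\times\{(i,j)\}$ proves (1).

For (2), fix $a\in\Sigma$ and let $P_i$ be the set of $g$ for which the edge between $(g,0,i)$ and $(ag,1,i)$ is in $S$. The square given by $(g,a,b)$ has both horizontal edges in $S$ exactly if $g\in P_0$ and $gb\in P_1$. Apply the bound, sum over $a$, and treat the vertical edges in the same way.

For (3), the adjacency operator of $X$ has eigenvalues $2D,0,0,-2D$ on the functions that are constant on each of the four parts. On their orthogonal complement it has norm at most $D/16$. Hence every $Y\subseteq V$ has at least $(2D-D/16)\,|Y|(4N-|Y|)/(4N)$ outgoing edges, and $X$ is connected. If all components of $X-S$ have at most $2N$ vertices, then some union $Y$ of them satisfies $N\leq|Y|\leq3N$. This forces $|S|\geq N$.
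\end{proof}

Let $U$ be a vector space over $\FF$. A \emph{cochain} is a map $\lambda\colon E\to U$. We define $\delta\lambda\colon F\to U$ by $\delta\lambda(f)\coloneqq\sum_{e\in f}\lambda(e)$, and we write $\wt{\cdot}$ for the number of non-zero values of a map. Two cochains $\lambda,\lambda'$ are \emph{equivalent} if there is $g\colon V\to U$ with $\lambda'(vw)=\lambda(vw)+g(v)+g(w)$ for all edges $vw$. Equivalent cochains have the same sum over every element of the cycle space. In particular, $\delta\lambda=\delta\lambda'$.

\begin{lemma}
\label{lem:cob}
Every cochain $\lambda$ with $\wt\lambda\leq N/32$ is equivalent to a cochain $\lambda'$ with $\wt{\lambda'}\leq\frac{16}{D}\wt{\delta\lambda}$.
\end{lemma}
\begin{proof}
We may assume that $\wt\lambda$ is minimal in its equivalence class. Let $S$ be the set of edges with non-zero value. A \emph{corner} is a square together with one of its vertices. Give a corner weight $1$ if its two edges have different values, weight $-2$ if they have the same non-zero value, and weight $0$ otherwise. We estimate the total weight $\omega$ in two ways.

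Each square contributes at most $4$. Suppose that $\delta\lambda(f)=0$ and that $f$ has no two opposite edges in $S$. Then $f$ has either no edge in $S$ or exactly two, which are adjacent and have the same value. In both cases $f$ contributes $0$. By Lemma~\ref{lem:exp}(2),
\begin{equation}
\label{eq:weight}
\omega\leq4\wt{\delta\lambda}+D|S|/8.
\end{equation}

Now fix a vertex $v$ that lies on $d$ edges of $S$. For $y\in U$, let $h_y$ and $h'_y$ be the numbers of horizontal and vertical edges at $v$ with value $y$, and set $n_y\coloneqq h_y+h'_y$. Adding $y$ to all edges at $v$ gives an equivalent cochain, so minimality yields $n_y\leq n_0=2D-d$. Also $\sum_{y\neq0}n_y=d$ and $h_yh_y'\leq n_y^2/4$. Therefore the corners at $v$ have total weight
\[
D^2-h_0h_0'-3\sum_{y\neq0}h_yh_y'\ \geq\ Dd-\frac{d^2}4-\frac34\,d\min\{d,2D-d\}.
\]
The right side equals $d(D-d)$ for $d\leq D$ and $d(d-D)/2$ for $d\geq D$. So it is never negative, and it is at least $dD/2$ if $d\leq D/2$.

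At most $4|S|/D$ vertices have $d>D/2$. By Lemma~\ref{lem:exp}(1) they span at most $|S|/4$ edges. Hence at least $3|S|/4$ edges of $S$ have an endpoint with $d\leq D/2$, and $\omega\geq3D|S|/8$. Together with~\eqref{eq:weight}, this gives $D|S|\leq16\wt{\delta\lambda}$.
\end{proof}

\section{The graphs and their automorphisms}
\label{sec:graphs}

\paragraph{The base graph.}
We define a bipartite graph $B$, whose vertices we call \emph{nodes} and whose edges we call \emph{wires}. The left nodes are the squares $f\in F$ and a node $e^L$ for each $e\in E$. The right nodes are the vertices $v\in V$ and a node $e^R$ for each $e\in E$. The wires are
\[
e^Lv\quad(v\in e),\qquad e^Le^R,\qquad fe^R\quad(e\in f).
\]
All degrees lie between $3$ and $2D$. The wires $e^Lv$ form a subdivision of $X$. Accordingly, we regard $t\in\FF^E$ as the vector with value $t(e)$ on both wires $e^Lv$ and value $0$ on wires of the other two kinds. This does not change $\partial t$. The cycle space $Z$ of $X$ thus becomes a subspace of the cycle space $\widehat Z$ of $B$.

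A set of left nodes is \emph{even} if every right node has an even number of neighbors in it, and symmetrically for sets of right nodes. For even sets $\alpha$ of left nodes and $\beta$ of right nodes, let $\alpha*\beta$ be the set of wires between them. This product is bilinear and takes values in $\widehat Z$. For $f\in F$ and $v\in V$, set
\[
\alpha_f\coloneqq\{f\}\cup\{e^L\mid e\in f\},\qquad\beta_v\coloneqq\{v\}\cup\{e^R\mid v\in e\}.
\]

\begin{lemma}
\label{lem:hexagon}
The sets $\alpha_f$ and $\beta_v$ are even. We have $\alpha_f*\beta_v=0$ unless $v$ lies on $f$, and $\sum_{v\in f}\alpha_f*\beta_v$ is the element of $Z$ formed by the four edges of $f$.
\end{lemma}
\begin{proof}
A vertex lies on zero or two edges of a given square. It follows that every node has zero or two neighbors in $\alpha_f$, and likewise in $\beta_v$. The set $\alpha_f*\beta_v$ consists of the wires $e^Lv$, $e^Le^R$, and $fe^R$ for the edges $e$ with $v\in e\in f$. In the sum over $v\in f$, the wires $e^Le^R$ and $fe^R$ occur twice and cancel.
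\end{proof}

\paragraph{Gadgets.}
For $d\geq3$ and $c\in\FF$, let $P_{d,c}$ be the following chain of CFI gadgets. It has color classes $\{p_i^0,p_i^1\}$ for $1\leq i\leq d$, called \emph{ports}, and color classes $\{o_i^0,o_i^1\}$ for $2\leq i\leq d-2$. We also write $o_1^y\coloneqq p_1^y$ and $o_{d-1}^y\coloneqq p_d^{y+c}$. For $2\leq i\leq d-1$ there is a color class of four vertices $m_i^{y,y'}$ with $y,y'\in\FF$, where $m_i^{y,y'}$ is adjacent to $o_{i-1}^y$, $p_i^{y'}$, and $o_i^{y+y'}$.

The graph $P_{d,c}$ is connected. Swaps of the three pairs adjacent to a class of four vertices extend to that class exactly if their number is even, and then uniquely. Hence the map $p_i^y\mapsto p_i^{y+\kappa_i}$ extends to an isomorphism $P_{d,c}\to P_{d,c'}$ if and only if $\sum_i\kappa_i=c+c'$, and the extension is unique.

\paragraph{The graphs.}
Let $c$ assign an element of $\FF$ to each node. For every node $u$, the graph $G(c)$ contains two copies of $P_{\deg(u),c(u)}$. We call them \emph{sheets} and index them by $x\in\FF$. Together they form the \emph{block} of $u$. Corresponding color classes of the two sheets are merged, and the resulting classes are ordered in a way that does not depend on $c$. The ports are indexed by the wires at $u$. We write $(u,w,x,y)$ for the vertex $p_w^y$ in sheet $x$. For each wire $w=\ell r$ with left end $\ell$, we add the edges
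\[
(\ell,w,x,y)\sim(r,w,x',y')\quad\Longleftrightarrow\quad y+y'=xx'.
\]
They form an $8$-cycle. The graph $G(c)$ has $\Theta(N)$ vertices, all degrees are $3$ or $4$, and all color classes have size $4$ or $8$. Fix $v_0\in V$, and set $G_0\coloneqq G(0)$ and $G_1\coloneqq G(\{v_0\})$.

An isomorphism from the block of $u$ in $G_0$ to the block of $u$ in $G(c)$ maps sheets to sheets, since these are the connected components of the block. On the ports it therefore has the form
\[
(u,w,x,y)\mapsto\bigl(u,\,w,\,x+\varepsilon_u,\,y+\kappa_u^x(w)\bigr),
\]
where $\varepsilon_u\in\FF$ and
\begin{equation}
\label{eq:block}
\sum_{w\ni u}\kappa_u^x(w)=c(u)\qquad\text{for both }x\in\FF.
\end{equation}
Conversely, such data determine a unique isomorphism of blocks. Isomorphisms of the blocks of $\ell$ and $r$ preserve the edges along the wire $w=\ell r$ if and only if
\begin{equation}
\label{eq:wire}
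\kappa_\ell^x(w)+\kappa_r^{x'}(w)=(x+\varepsilon_\ell)(x'+\varepsilon_r)+xx'\qquad\text{for all }x,x'\in\FF.
\end{equation}

\begin{lemma}
\label{lem:noniso}
The graphs $G_0$ and $G_1$ are not isomorphic.
\end{lemma}
\begin{proof}
Suppose there is an isomorphism. With $x=0$ and $x'=\varepsilon_r$, Equation~\eqref{eq:wire} gives $\kappa_\ell^0(w)=\kappa_r^{\varepsilon_r}(w)$. Call this value $\kappa(w)$. By~\eqref{eq:block}, the sum of $\kappa(w)$ over the wires at $u$ is $1$ for $u=v_0$ and $0$ for all other nodes. Summing over all nodes counts each wire twice and gives $0=1$.
\end{proof}

Set $\Gamma\coloneqq\Aut(G_0)$. Each of the following choices of data satisfies~\eqref{eq:block} and~\eqref{eq:wire} with $c=0$, and so defines an element of $\Gamma$. Values that are not mentioned are zero.
\begin{itemize}
\item For $z\in\widehat Z$, take $\kappa_u^x(w)=z(w)$. We denote this automorphism by $z$ as well.
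\item For an even set $\alpha$ of left nodes, take $\varepsilon_\ell=\alpha(\ell)$ and $\kappa_r^{x'}(\ell r)=\alpha(\ell)\,x'$. We denote it by $\sigma_\alpha$.
\item For an even set $\beta$ of right nodes, take $\varepsilon_r=\beta(r)$ and $\kappa_\ell^{x}(\ell r)=\beta(r)\,x$. We denote it by $\tau_\beta$.
\end{itemize}
All three assignments are group homomorphisms into $\Gamma$.

\begin{lemma}
\label{lem:comm}
For all even $\alpha$ and $\beta$ we have $\sigma_\alpha\tau_\beta\sigma_\alpha\tau_\beta=\alpha*\beta$.
\end{lemma}
\begin{proof}
It suffices to compare the actions on ports. Fix a wire $\ell r$, and set $a=\alpha(\ell)$ and $b=\beta(r)$. On the coordinates $(x,y)$ at the left end, the four factors act in turn as
\[
(x,y)\mapsto(x,y+bx)\mapsto(x+a,y+bx)\mapsto(x+a,y+ab)\mapsto(x,y+ab).
\]
At the right end they act as
\[
(x,y)\mapsto(x+b,y)\mapsto(x+b,y+ax+ab)\mapsto(x,y+ax+ab)\mapsto(x,y+ab).\qedhere
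\]
\end{proof}

\section{Limiting support sizes}
\label{sec:supports}

\begin{definition}
Let $a$ be an element of a set on which $\Gamma$ acts. A set $S\subseteq E$ is a \emph{support} of $a$ if every $z\in Z$ that vanishes on $S$ fixes $a$.
\end{definition}

Since $Z$ is abelian, a support of $a$ is a support of every element of the orbit $Za$. Supports refer only to $Z$, but the next lemma bounds them by the orbit under the whole group $\Gamma$. Its use of commutators and rank follows~\cite{Ope26}.

\begin{lemma}
\label{lem:support}
If $a$ has a support of size at most $N/32$ and $|\Gamma a|\leq M$, then $a$ has a support of size at most $256\,D\log M$.
\end{lemma}
\begin{proof}
Let $S$ be the given support. Let $U$ be the quotient of $\widehat Z$ by the stabilizer of $a$ in $\widehat Z$, and let $\pi\colon\widehat Z\to U$ be the quotient map. For $z\in Z$, the value $\pi(z)$ is a linear function of $z|_S$. Extending this function linearly to $\FF^S$, we obtain a cochain $\lambda\colon E\to U$ that vanishes outside $S$ and satisfies
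\[
\pi(z)=\sum_{e\in E}z(e)\lambda(e)\qquad\text{for all }z\in Z.
\]
Every equivalent cochain satisfies the same identity, so its non-zero edges form a support of $a$. By Lemma~\ref{lem:cob}, it suffices to prove $\wt{\delta\lambda}\leq16D^2\log M$.

Lemma~\ref{lem:hexagon} gives $\delta\lambda(f)=\sum_{v\in f}\pi(\alpha_f*\beta_v)$. Hence $\pi(\alpha_f*\beta_v)\neq0$ for at least $\wt{\delta\lambda}$ pairs $(f,v)$. A random linear form on $U$ is non-zero on a given non-zero vector with probability $1/2$. So there is a linear form $\mu$ for which the matrix
\[
\Psi\coloneqq\bigl(\mu\pi(\alpha_f*\beta_v)\bigr)_{f\in F,\,v\in V}
\]
has at least $\wt{\delta\lambda}/2$ non-zero entries.

For $\xi\in\FF^F$ and $\eta\in\FF^V$, set $\alpha_\xi\coloneqq\sum_f\xi(f)\alpha_f$ and $\beta_\eta\coloneqq\sum_v\eta(v)\beta_v$. Then $\xi^{\mathsf T}\Psi\eta=\mu\pi(\alpha_\xi*\beta_\eta)$. The vectors $\xi$ for which $\sigma_{\alpha_\xi}$ fixes $a$ form a subspace of index at most $M$, and so do the vectors $\eta$ for which $\tau_{\beta_\eta}$ fixes $a$. For such $\xi$ and $\eta$, Lemma~\ref{lem:comm} shows that $\alpha_\xi*\beta_\eta$ fixes $a$, whence $\xi^{\mathsf T}\Psi\eta=0$. Both subspaces have codimension at most $\log M$, so $\Psi$ has rank at most $2\log M$.

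By Lemma~\ref{lem:hexagon}, each row of $\Psi$ has at most $4$ non-zero entries and each column has at most $D^2$. Choose a basis of the row space among the rows. Every non-zero column has a non-zero entry in one of these rows, so there are at most $8\log M$ non-zero columns. Thus $\wt{\delta\lambda}/2\leq8D^2\log M$.
\end{proof}

\section{Correspondences}
\label{sec:corr}

In this section we show that the computations on $G_0$ and $G_1$ agree as long as supports are small. This plays the role of the transfer theorems in~\cite{BGS99,DRR08,Ope26}, but we work directly with the current structures.

For $S\subseteq E$ with $|S|<N$, let $T(S)$ be the set of all $t\in\FF^E$ such that $\partial t=\{v_0\}+\{v\}$ for some vertex $v$ in the largest component of $X-S$. One may think of $t$ as moving the parity defect from $v_0$ to $v$.

\begin{lemma}
\label{lem:T}
Let $S\subseteq S'\subseteq E$ with $|S'|<N$.
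\begin{enumerate}[label=(T\arabic*),leftmargin=3.5em]
\item\label{T1} We have $\emptyset\neq T(S')\subseteq T(S)$.
\item\label{T2} For all $t,t'\in T(S)$, some $z\in Z$ agrees with $t+t'$ on $S$.
\item\label{T3} For every $t\in T(S)$, some $t'\in T(S')$ agrees with $t$ on $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:exp}(3), $X$ is connected and the largest component of $X-S'$ lies in that of $X-S$. This gives~\ref{T1}. For~\ref{T2}, write $\partial(t+t')=\{v\}+\{v'\}$ with $v,v'$ in the largest component of $X-S$, and add to $t+t'$ a path from $v$ to $v'$ in this component. For~\ref{T3}, choose $t''\in T(S')$, apply~\ref{T2} to $t$ and $t''$, and set $t'\coloneqq t''+z$.
\end{proof}

For the rest of this section, fix $k\geq2$ and $s\geq2D$ with $ks\leq N/32$. All relations have arity at most $k$. We only apply $T$ to unions of at most $2k$ sets of size at most $s$, so Lemma~\ref{lem:T} is always available.

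\begin{definition}
\label{def:corr}
Let $\fA$ and $\fA'$ be structures over the same vocabulary, and let $\Gamma$ act on $\fA$ by automorphisms. A \emph{correspondence} from $\fA$ to $\fA'$ assigns to each element $a$ of $\fA$ a support $S(a)$ of size at most $s$ that depends only on the orbit $Za$. It also assigns to each $t\in T(S(a))$ an element $\varphi_t(a)$ of $\fA'$. For a tuple $\bar a$, let $S(\bar a)$ be the union of the supports of its entries. We require the following.
\begin{enumerate}[label=(C\arabic*),leftmargin=3.5em]
\item\label{C1} If $t,t'\in T(S(a))$ and $z\in Z$ agrees with $t+t'$ on $S(a)$, then $\varphi_{t'}(a)=\varphi_t(za)$.
\item\label{C2} If $\psi$ is an atomic formula, possibly an equality, and $t\in T(S(\bar a))$, then $\fA\models\psi(\bar a)$ if and only if $\fA'\models\psi(\varphi_t(\bar a))$.
\item\label{C3} Every element of $\fA'$ is of the form $\varphi_t(a)$.
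\end{enumerate}
\end{definition}

Condition~\ref{C1} has two consequences that we use repeatedly. Taking $z=0$ shows that $\varphi_t(a)$ depends only on the restriction of $t$ to $S(a)$. Together with~\ref{T2}, it shows that the image $\varphi_t(O)$ of a $Z$-orbit $O$ does not depend on $t$.

\begin{lemma}
\label{lem:start}
There is a correspondence from $G_0$ to $G_1$.
\end{lemma}
\begin{proof}
Let $a$ lie in the block of the node $u$. If $u\in V$, let $S(a)$ be the set of the $2D$ edges of $X$ at $u$. If $u=e^L$, let $S(a)\coloneqq\{e\}$. Otherwise let $S(a)\coloneqq\emptyset$. The values of a vector in $\FF^E$ on the wires at $u$ are determined by its restriction to $S(a)$, so $S(a)$ is a support.

Let $t\in T(S(a))$, and write $\partial t=\{v_0\}+\{v\}$ with $v$ in the largest component of $X-S(a)$. Then $v\neq u$, because $u$ is either not a vertex of $X$ or isolated in $X-S(a)$. Hence $\sum_{w\ni u}t(w)=1$ exactly if $u=v_0$. By~\eqref{eq:block}, the data $\varepsilon_u=0$ and $\kappa_u^x(w)=t(w)$ define an isomorphism from the block of $u$ in $G_0$ to the block of $u$ in $G_1$. Let $\varphi_t(a)$ be the image of $a$.

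In the situation of~\ref{C1}, the isomorphisms $\varphi_{t'}$ and $\varphi_t\circ z$ have the same data, so they coincide. The maps preserve color classes and the edges inside blocks, and along a wire both sides of~\eqref{eq:wire} vanish. This proves~\ref{C2}. Condition~\ref{C3} is clear.
\end{proof}

\begin{lemma}
\label{lem:formulas}
For every correspondence, Condition~\ref{C2} holds for all $\LC^k$-formulas. In particular, $\fA$ and $\fA'$ are $\LC^k$-equivalent.
\end{lemma}
\begin{proof}
Write $S(O)$ for the support assigned to the elements of a $Z$-orbit $O$. Choose $t_O\in T(S(O))$ arbitrarily for each $O$. We claim that the union of the maps $\varphi_{t_O}|_O$ is a bijection from $\fA$ to $\fA'$. Each of these maps is injective by~\ref{C2}. The images do not depend on the chosen vectors. For distinct orbits $O$ and $O'$ we may thus use a common $t\in T(S(O)\cup S(O'))$, and~\ref{C2} shows that their images are disjoint. By~\ref{C3}, the images cover $\fA'$.

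Now we use induction on formulas. By~\ref{T1}, Boolean connectives pose no problem. Consider a formula $\exists^{\geq m}y\,\psi(\bar x,y)$, a tuple $\bar a$ of length less than $k$, and $t\in T(S(\bar a))$. By~\ref{T3}, we can choose each $t_O$ in $T(S(\bar a)\cup S(O))$ so that it agrees with $t$ on $S(\bar a)$. Then $\varphi_{t_O}(\bar a)=\varphi_t(\bar a)$. By induction, the resulting bijection maps the elements $b$ with $\fA\models\psi(\bar a,b)$ onto the elements $b'$ with $\fA'\models\psi(\varphi_t(\bar a),b')$.
\end{proof}

In the next lemma, the support of a new element need not be related to the supports of the tuples that represent it. This allows us to use the smaller supports provided by Lemma~\ref{lem:support}.

\begin{lemma}
\label{lem:step}
Suppose there is a correspondence from $\fA$ to $\fA'$, and let $I$ be a $k$-interpretation applicable to both. If every element of $I(\fA)$ has a support of size at most $s$, then there is a correspondence from $I(\fA)$ to $I(\fA')$.
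\end{lemma}
\begin{proof}
For the elements $b$ of $I(\fA)$, choose supports $S^*(b)$ of size at most $s$ that are constant on $Z$-orbits. Let $t\in T(S^*(b))$. A \emph{lift} of $(b,t)$ consists of a tagged tuple $\bar a$ representing $b$ and a vector $\hat t\in T(S^*(b)\cup S(\bar a))$ that agrees with $t$ on $S^*(b)$. Lifts exist by~\ref{T3}. By Lemma~\ref{lem:formulas}, the tagged tuple $\varphi_{\hat t}(\bar a)$ represents an element of $I(\fA')$. We define $\varphi^*_t(b)$ to be this element.

We prove independence of the lift and~\ref{C1} together. Let $t,t'\in T(S^*(b))$, and let $z\in Z$ agree with $t+t'$ on $S^*(b)$. Let $(\bar a,\hat t)$ be a lift of $(zb,t)$, and let $(\bar a',\hat t')$ be a lift of $(b,t')$. Set $S\coloneqq S^*(b)\cup S(\bar a)\cup S(\bar a')$. By~\ref{T3} we may assume $\hat t,\hat t'\in T(S)$, without changing $\varphi_{\hat t}(\bar a)$ or $\varphi_{\hat t'}(\bar a')$. By~\ref{T2}, some $z'\in Z$ agrees with $\hat t+\hat t'$ on $S$. Then $z'$ agrees with $z$ on $S^*(b)$, so $z'b=zb$. Thus $\bar a$ and $z'\bar a'$ represent the same element. By Lemma~\ref{lem:formulas}, applied to $\psi^=$, so do
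\[
\varphi_{\hat t}(\bar a)\qquad\text{and}\qquad\varphi_{\hat t}(z'\bar a')=\varphi_{\hat t'}(\bar a').
\]
The case $t=t'$ and $z=0$ shows that $\varphi^*$ is well defined. The general case is~\ref{C1}.

For~\ref{C2}, let $\bar b=(b_1,\dots,b_r)$ be represented by $\bar a_1,\dots,\bar a_r$, and let $t\in T(S^*(\bar b))$. By~\ref{T3}, some $\hat t\in T(S^*(\bar b)\cup S(\bar a_1)\cup\dots\cup S(\bar a_r))$ agrees with $t$ on $S^*(\bar b)$. This vector gives a lift for every $b_i$. Now apply Lemma~\ref{lem:formulas} to the formula of $I$ that defines the relation in question.

For~\ref{C3}, let $\bar a'$ represent an element of $I(\fA')$. Each entry of $\bar a'$ lies in the image of some $Z$-orbit $O_i$ of $\fA$. Choose $t\in T(\bigcup_iS(O_i))$. Since the image of an orbit does not depend on $t$, there is a tagged tuple $\bar a$ with entries in these orbits and $\varphi_t(\bar a)=\bar a'$. By Lemma~\ref{lem:formulas}, it represents an element $b$ of $I(\fA)$. By~\ref{T3} we may assume $t\in T(S(\bar a)\cup S^*(b))$, and then $\bar a'$ represents $\varphi_t^*(b)$.
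\end{proof}

\section{Proof of the main theorem}
\label{sec:main}

\begin{theorem}
\label{thm:main}
There is a constant $c>0$ such that for all sufficiently large $n$ there are non-isomorphic colored graphs $G_0$ and $G_1$ with at most $n$ vertices, maximum degree $4$, and color classes of size at most $8$ that have the following property.

Let $k,M\geq2$ satisfy $k\log M\leq cn$. Set $\fA_0\coloneqq G_0$ and $\fA_0'\coloneqq G_1$. For $1\leq i\leq m$, let $\fA_i=I_i(\fA_{i-1})$ and $\fA_i'=I_i(\fA'_{i-1})$, where $I_i$ is a $k$-interpretation applicable to both structures. If all orbits of $\Aut(G_0)$ on $\fA_1,\dots,\fA_m$ have size at most $M$, then $\fA_m$ and $\fA_m'$ are $\LC^k$-equivalent.
\end{theorem}
\begin{proof}
Take the graphs of Section~\ref{sec:graphs} for the largest prime $q\equiv1\pmod{4p}$ for which they have at most $n$ vertices. They are non-isomorphic by Lemma~\ref{lem:noniso}. By the prime number theorem for arithmetic progressions, $N=\Omega(n)$. Choose $c$ so that $cn\leq N/(8192D)$ for all large $n$, and set $s\coloneqq256D\log M$. Then $s\geq2D$ and $ks\leq N/32$.

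We show by induction that there is a correspondence from $\fA_i$ to $\fA_i'$. Lemma~\ref{lem:start} covers $i=0$. For $i\geq1$, every element of $\fA_i$ is represented by a tagged tuple $\bar a$ over $\fA_{i-1}$, so it has the support $S(\bar a)$ of size at most $ks\leq N/32$. By Lemma~\ref{lem:support}, it also has a support of size at most $s$. Lemma~\ref{lem:step} completes the induction step. The theorem now follows from Lemma~\ref{lem:formulas}.
\end{proof}

Systems of equations and propositional formulas are presented by their incidence structures. In the next statement, $n$ bounds the number of elements of the input.

\begin{corollary}
\label{cor:main}
Every DeepWL-algorithm and every choiceless program that decides one of the following problems has running time $2^{\Omega(n)}$.
\begin{enumerate}
\item Isomorphism of colored graphs of maximum degree $4$ with color classes of size at most $8$.
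\item Isomorphism of uncolored graphs.
\item Solvability of linear equations over $\FF$ with at most three variables per equation.
\item 3-SAT.
\end{enumerate}
\end{corollary}
\begin{proof}
For each problem we give a bounded number of $k$-interpretations, with a constant $k\geq4$, that turn $G_0$ into a positive instance and $G_1$ into a negative instance, both of size $O(n)$. The orbits of $\Gamma$ on $G_0$ have size at most $8$, so they have bounded size throughout these steps.

This suffices for the following reason. A correct DeepWL-algorithm answers differently on the two instances. By Lemma~\ref{lem:dwl}, its two runs apply the same $4$-interpretations until they reach structures that are not $\LC^3$-equivalent. By Theorem~\ref{thm:main}, the run on the positive instance has by then created an orbit with more than $2^{cn/k}$ elements. Padding is an interpretation that adds only fixed elements, so the same holds for padded instances. A choiceless program with running time $T$ on the instances yields a DeepWL-algorithm with running time $(n+T)^{O(1)}$ on their padded versions. Hence $T=2^{\Omega(n)}$.

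For (1), add a fixed marked copy of $G_0$. This produces the pairs $(G_0,G_0)$ and $(G_0,G_1)$.

For (2), first remove the colors. Add a path whose $j$-th vertex is adjacent to the whole $j$-th color class. Attach two leaves to the first vertex of the path and one leaf to each of its other vertices. There are no other leaves, so every isomorphism of the resulting uncolored graphs respects the path and hence the color classes. Then proceed as in (1).

For (3), let $i\in\{0,1\}$. For a node $u$, consider the subgraphs of $G_0$ and $G_i$ induced by the blocks of $u$ and its neighbors, and let $\mathcal I_u$ be the set of isomorphisms from the first to the second. Define $\mathcal I_w$ for a wire $w$ in the same way, using the blocks of its two ends. Introduce a variable $y_{u,\rho}$ for each $\rho\in\mathcal I_u$. For all nodes $u$, all wires $w=\ell r$, and all $\theta\in\mathcal I_w$, take the equations
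\[
\sum_{\rho\in\mathcal I_u}y_{u,\rho}=1,\qquad
\sum_{\theta\subseteq\rho\in\mathcal I_\ell}y_{\ell,\rho}=\sum_{\theta\subseteq\rho\in\mathcal I_r}y_{r,\rho}.
\]
For $i=0$, the restrictions of the identity give a solution. Suppose there is a solution for $i=1$. Each $\rho\in\mathcal I_u$ determines values $\kappa_\rho(w)$ on the wires at $u$, as in the proof of Lemma~\ref{lem:noniso}. The value $\kappa_\rho(w)$ depends only on the restriction of $\rho$ to the two ends of $w$. By the second family of equations, $\kappa(w)\coloneqq\sum_{\rho\in\mathcal I_u}y_{u,\rho}\,\kappa_\rho(w)$ is therefore the same for both ends $u$ of $w$. By the first family and~\eqref{eq:block}, we have $\sum_{w\ni u}\kappa(w)=1$ exactly if $u=v_0$. Summing over all nodes gives a contradiction.

Each isomorphism $\rho$ or $\theta$ is described by a bounded tuple of vertices of $G_i$ that satisfies a quantifier-free condition on its edges and lies in prescribed color classes. So the system arises from $G_i$ by one interpretation, independent of $i$, with a bounded number of variables. It has $O(n)$ equations of bounded length. A second interpretation replaces each equation, for every ordering of its variables, by a chain of equations with at most three variables that computes the partial sums in fresh variables.

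For (4), replace each of these equations by at most four clauses.
\end{proof}

\section{Graphs with small color classes}
\label{sec:small}

We now show that the bound $8$ in Theorem~\ref{thm:main} cannot be lowered. We begin with a fact about small permutation groups. Call a normal subgroup $K$ of a group $\Delta$ \emph{ternary} if $\Delta/K$ is cyclic of order $3$ or isomorphic to $S_3$. In this case, let $K^+/K$ be the subgroup of order $3$ in $\Delta/K$. Then $K^+$ has index at most $2$ in $\Delta$, so it contains all elements of odd order.

\begin{lemma}
\label{lem:ternary}
Let $\Delta$ be a transitive group of degree at most $7$, and let $P$ be a Sylow $3$-subgroup. Then the natural map $P\to\prod_KK^+/K$, where $K$ ranges over the ternary subgroups, is surjective.
\end{lemma}
\begin{proof}
The group $P$ is a vector space over $\mathbb F_3$ of dimension at most $2$. Each ternary $K$ gives a non-zero linear form $P\to K^+/K$ with kernel $P\cap K$. We show that these forms are linearly independent.

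Suppose $P\cap K=P\cap K'$. Then $K$ contains a Sylow $3$-subgroup of $K'$, so the image of $K'$ in $\Delta/K$ is a normal subgroup of order prime to $3$. It must be trivial. Hence $K'\leq K$, and by symmetry $K=K'$. Thus distinct ternary subgroups give forms with distinct kernels, and it suffices to show that there are at most two of them. This is clear for $|P|\leq3$.

If $|P|=9$, then $P$ is generated by two disjoint $3$-cycles $a$ and $b$. By transitivity, some conjugate $a'$ of $a$ moves a point that $b$ moves. The group $\langle a',b\rangle$ moves at most five points, so $\langle a'\rangle$ and $\langle b\rangle$ are Sylow $3$-subgroups of it and are conjugate. A normal subgroup of $\Delta$ that contains one of $a,b$ therefore contains both. So neither $\langle a\rangle$ nor $\langle b\rangle$ is a kernel, and $P$ has only two other subgroups of order $3$.
\end{proof}

Let $G$ and $G'$ be colored graphs with color classes of size at most $7$, and write $\equiv$ for $\LC^{21}$-equivalence. Assume $G\equiv G'$, since otherwise the graphs are not isomorphic. We use the \emph{extension property}: if $\bar a\equiv\bar a'$ and $\bar a\bar b$ has length at most $21$, then $\bar a\bar b\equiv\bar a'\bar b'$ for some $\bar b'$.

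Let $C_1,\dots,C_m$ be the $\equiv$-classes of vertices of $G$, and let $C_1',\dots,C_m'$ be the corresponding classes of $G'$. They have size at most $7$. Let $\bar c_i$ enumerate $C_i$. Define $\Gamma_i$ as the set of permutations $\gamma$ of $C_i$ with $\bar c_i\equiv\gamma\bar c_i$, and $\Lambda_i$ as the set of bijections $\sigma\colon C_i\to C_i'$ with $\bar c_i\equiv\sigma\bar c_i$. These sets do not depend on the enumeration, and $\Gamma_i$ is a group. By the extension property, $\Gamma_i$ is transitive and $\Lambda_i$ is a non-empty coset $\sigma\Gamma_i$.

For $i\neq j$, let $\Gamma_{ij}\leq\Gamma_i\times\Gamma_j$ consist of the pairs that form an automorphism of $G[C_i\cup C_j]$. Let $\Lambda_{ij}\subseteq\Lambda_i\times\Lambda_j$ consist of the pairs that form an isomorphism from $G[C_i\cup C_j]$ to $G'[C_i'\cup C_j']$. Then $G\cong G'$ if and only if there are $\sigma_i\in\Lambda_i$ with $(\sigma_i,\sigma_j)\in\Lambda_{ij}$ for all $i\neq j$.

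By the extension property, $\Gamma_{ij}$ projects onto both factors and $\Lambda_{ij}$ is a non-empty coset of it. Set $K_{ij}\coloneqq\{\gamma\mid(\gamma,1)\in\Gamma_{ij}\}$. By Goursat's lemma, $K_{ij}$ is normal in $\Gamma_i$, and $\Gamma_{ij}$ consists of the pairs matched by an isomorphism $\Gamma_i/K_{ij}\to\Gamma_j/K_{ji}$. Each normal subgroup $K\geq K_{ij}$ of $\Gamma_i$ thus corresponds to a normal subgroup $K'\geq K_{ji}$ of $\Gamma_j$ with $\Gamma_i/K\cong\Gamma_j/K'$, and we get a bijection
\[
\Lambda_i/K\to\Lambda_j/K',\qquad\sigma K\mapsto\sigma'K'\quad\text{for }(\sigma,\sigma')\in\Lambda_{ij}.
\]
We call it the \emph{transport} from $(i,K)$ to $(j,K')$. For fixed $i$ and $j$, transports preserve inclusions between cosets. A pair $(\sigma,\sigma')$ lies in $\Lambda_{ij}$ exactly if $\sigma K_{ij}$ is transported to $\sigma'K_{ji}$.

\begin{lemma}
\label{lem:transport}
\begin{enumerate}
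\item For $i\neq j$, we have $K_{ij}=K_{ji}=1$ or the group $\Gamma_i/K_{ij}$ embeds into $S_3$.
\item If a sequence of transports leads from $(i,K)$ to $(i,K')$, then $K=K'$ and the composition is the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we may assume by symmetry that $K_{ij}\neq1$. Since $\Gamma_i$ is transitive, the orbits of $K_{ij}$ on $C_i$ have a common size, which is at least $2$. So there are at most three of them. Vertices in the same orbit have the same neighbors in $C_j$. Hence every element of $\Gamma_i$ that fixes each orbit setwise lies in $K_{ij}$, and $\Gamma_i/K_{ij}$ acts faithfully on the set of orbits.

For (2), let the sequence pass through the indices $i=i_0,i_1,\dots,i_l=i$, and let $\sigma\in\Lambda_i$. Starting from $\sigma_0=\sigma$, the extension property successively yields $\sigma_{h+1}\in\Lambda_{i_{h+1}}$ with
\[
(\bar c_i,\ \bar c_{i_h},\ \bar c_{i_{h+1}})\equiv(\sigma\bar c_i,\ \sigma_h\bar c_{i_h},\ \sigma_{h+1}\bar c_{i_{h+1}}).
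\]
Then $(\sigma_h,\sigma_{h+1})\in\Lambda_{i_hi_{h+1}}$, and $\sigma_l=\sigma$ because $\equiv$ preserves equalities. So the composition maps $\sigma K$ to $\sigma K'$ for every $\sigma$. As it is a bijection, $K=K'$.
\end{proof}

The \emph{sign system} has an unknown $x_{i,K}\in\Lambda_i/K$ for every $i$ and every subgroup $K$ of index $2$ in $\Gamma_i$. It requires that the unknowns be compatible with all transports and that, for each $i$, the cosets $x_{i,K}$ have a common element.

\begin{lemma}
\label{lem:sign}
The graphs $G$ and $G'$ are isomorphic if and only if the sign system is solvable.
\end{lemma}
\begin{proof}
An isomorphism yields a solution. Conversely, take a solution and set $x_{i,\Gamma_i}\coloneqq\Lambda_i$. We extend it in three steps.

First, partition the pairs $(i,K)$ with $K$ ternary into classes connected by transports. In each class, pick one pair, choose $x_{i,K}\in\Lambda_i/K$ inside $x_{i,K^+}$, and transport it to the other pairs. By Lemma~\ref{lem:transport}(2), the result is well defined and compatible with all transports. Since transports preserve inclusions, $x_{i,K}\subseteq x_{i,K^+}$ holds for all pairs.

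Second, we claim that for each $i$ all cosets $x_{i,K}$ chosen so far have a common element. Let $\sigma$ be a common element of those with index at most $2$. For ternary $K$ we then have $x_{i,K}\subseteq\sigma K^+$. By Lemma~\ref{lem:ternary}, there is $\gamma\in\Gamma_i$ of odd order with $\sigma\gamma\in x_{i,K}$ for all ternary $K$. Every subgroup of index $2$ contains $\gamma$, so $\sigma\gamma$ is the required element.

Third, join the indices $i$ and $j$ if $K_{ij}=K_{ji}=1$. In each component of this graph, pick one index $i$ and a common element $\sigma_i$ of the cosets $x_{i,K}$, and transport it to the other indices. Again this is well defined by Lemma~\ref{lem:transport}(2). Between joined indices every normal subgroup is transported, so each resulting $\sigma_j$ lies in all chosen cosets $x_{j,K}$.

If $i$ and $j$ are joined, then $(\sigma_i,\sigma_j)\in\Lambda_{ij}$ by construction. Otherwise $K_{ij}$ is ternary or has index at most $2$, by Lemma~\ref{lem:transport}(1). Then $\sigma_iK_{ij}=x_{i,K_{ij}}$ is transported to $x_{j,K_{ji}}=\sigma_jK_{ji}$, and again $(\sigma_i,\sigma_j)\in\Lambda_{ij}$.
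\end{proof}

\begin{theorem}
\label{thm:seven}
For colored graphs with color classes of size at most $7$, CPT decides isomorphism and defines a canonical ordered copy.
\end{theorem}
\begin{proof}
A CPT program tests whether $G\equiv G'$ and computes the ordered classes $C_i$ and $C_i'$. Each group, coset, and transport above is an object of bounded size that can be computed without choices.

The normal subgroups of $\Gamma_i$ can be ordered canonically. Indeed, consider the enumerations of $C_i$ in the least possible $\equiv$-class. Any two of them differ by an element of $\Gamma_i$, so they all identify a given normal subgroup with the same subgroup of $S_{|C_i|}$. We order these subgroups lexicographically.

The sign system is therefore a structure with a total preorder whose classes are the two-element sets $\Lambda_i/K$. Since $2^5$ does not divide $7!$, each $\Gamma_i$ has at most $15$ subgroups of index $2$. So the constraints fit into a fixed vocabulary. Identify each class with $\FF$ in any way. A transport is then an affine condition. So is the existence of a common element, because the permitted tuples form a translate of the image of the homomorphism $\Gamma_i\to\prod_K\Gamma_i/K$. Solvability is thus a polynomial-time property. By Theorem~\ref{thm:aggp} and Lemma~\ref{lem:sign}, CPT decides whether $G\cong G'$.

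To canonize $G$, list the unordered pairs of not necessarily distinct color classes lexicographically. Let $G^{(t)}$ retain only the edges that belong to the first $t$ pairs. We construct ordered graphs $H^{(t)}\cong G^{(t)}$, starting with the edgeless graph whose color classes are consecutive intervals. There are at most $2^{49}$ ways to add edges for the next pair to $H^{(t)}$, and at least one of them gives a graph isomorphic to $G^{(t+1)}$. Using the isomorphism test, we take the lexicographically first. The last graph is the canonical copy.
\end{proof}

\begin{corollary}
CPT captures polynomial time on colored graphs with color classes of size at most $q$ if and only if $q\leq7$.
\end{corollary}
\begin{proof}
For $q\leq7$, run the given polynomial-time algorithm on the canonical copy. For $q\geq8$, consider the property that the first and the second half of the color classes induce isomorphic colored graphs. It is decidable in polynomial time~\cite{FHL80}, but not in CPT by Corollary~\ref{cor:main}(1).
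\end{proof}

\section{Upper bound}
\label{sec:upper}

It remains to match the lower bound on arbitrary graphs. As in~\cite{Gol83,CG84}, we combine individualization with a decomposition into independent parts. The parts are a variant of the max-modules in~\cite{SS24}.

Let $\fX$ be a coherent configuration on $\Omega$. A basis relation $A\subseteq R\times R'$ between fibers $R$ and $R'$ is \emph{dominant} if $|A|>|R||R'|/2$. Let $W(v)$ be the union of the sets $vA$ over all non-dominant $A$. The \emph{sparse graph} of $\fX$ is the undirected graph that joins each $v$ to the vertices in $W(v)$. We use the potential
\[
\Phi(\fX)\coloneqq\sum_{R\text{ fiber}}\bigl(|R|-\sqrt{|R|}\bigr).
\]
It lies between $0$ and $|\Omega|$, and it does not increase when fibers are split or vertices are removed.

\begin{lemma}
\label{lem:progress}
Suppose $|\Omega|\geq2$ and the sparse graph of $\fX$ is connected. Let $v$ maximize $m\coloneqq|W(v)|$, let $R$ be its fiber, and let $\fX_v$ be the coherent closure after individualizing $v$. Then $|R|\leq2m^4$ and $\Phi(\fX_v)\leq\Phi(\fX)-\sqrt m/4$.
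\end{lemma}
\begin{proof}
If $W(v)=\Omega$, then $|R|\leq m$. Otherwise connectivity yields $w'\in W(v)$ and $w''\in W(w')\setminus W(v)$. Let $R'$ and $R''$ be their fibers, and let $A$ be the dominant relation containing $(v,w'')$. By coherence, every vertex of $vA$ lies in $W(w)$ for some $w\in W(v)$. Hence $|R''|<2|vA|\leq2m^2$. A non-dominant basis relation has degree between $1$ and $m$ on both sides, so the sizes of the fibers it joins differ by a factor of at most $m$. Thus $|R|\leq m|R'|\leq m^2|R''|\leq2m^4$.

In $\fX_v$, every set $vA$ is a union of fibers. If these sets divide a fiber of size $b$ into parts of sizes $b_1,\dots,b_l$, then its contribution to the potential drops by at least
\[
\sum_i\sqrt{b_i}-\sqrt b=\sum_i\sqrt{b_i}\,\bigl(1-\sqrt{b_i/b}\bigr).
\]
All terms on the right are non-negative. A part that comes from a non-dominant relation has $b_i\leq b/2$ and contributes at least $\sqrt{b_i}/4$. Over all fibers, the sizes of these parts sum to $m$. So the total drop is at least $\sqrt m/4$.
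\end{proof}

\begin{theorem}
\label{thm:upper}
Isomorphism of graphs with $n$ vertices can be decided in time $2^{O(n)}$ by a choiceless program and by a DeepWL-algorithm.
\end{theorem}
\begin{proof}
We recursively compute a canonical ordered copy of an arc-colored complete directed graph on $\Omega$. The case $|\Omega|=1$ is trivial. Otherwise, replace the coloring by that of the coherent closure $\fX$, with canonically named colors. The old colors can be read off from the new ones.
\begin{itemize}
\item If the sparse graph is disconnected, canonize the colored graph induced on each component and concatenate the results in lexicographic order. An arc between different components lies in the unique dominant relation between its two fibers, so its color can be filled in.
\item If the sparse graph is connected, let $R$ be the first fiber on which $|W(v)|$ is maximal. For every $v\in R$, give $v$ a new color and canonize. Take the lexicographically least result and restore the color.
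\end{itemize}

We claim that the recursion tree has at most $|\Omega|\cdot2^{24\Phi(\fX)}$ leaves. In the first case, the components partition $\Omega$ and none has larger potential than $\fX$. In the second case, Lemma~\ref{lem:progress} shows that there are at most $2m^4\leq2^{6\sqrt m}$ branches, and that in each of them the potential drops by at least $\sqrt m/4$. The claim follows by induction. An individualized vertex is isolated in the next sparse graph, so the depth is at most $2n$. Thus there are $2^{O(n)}$ recursive calls.

Each call is identified by the sequence of components and vertices that leads to it, which is a hereditarily finite set. A choiceless program generates all calls level by level and evaluates them from the leaves upwards. The results are ordered structures, so sorting and comparing them needs no choices. Finally, it compares the canonical copies of the two inputs.

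A DeepWL-algorithm can create the padding for this program itself, because applying \texttt{addPair} to the loops on a set of vertices duplicates that set. After $O(n)$ doublings, Theorem~\ref{thm:gsw} applies and gives total time $2^{O(n)}$.
\end{proof}

Together with Corollary~\ref{cor:main}, this determines the complexity up to the constant in the exponent.

\begin{corollary}
The complexity of graph isomorphism on $n$ vertices is $2^{\Theta(n)}$, both for DeepWL-algorithms and for choiceless programs with counting.
\end{corollary}

\begin{thebibliography}{DELLM22}

\bibitem[AGGP14]{AGGP14}
Faried Abu Zaid, Erich Gr\"adel, Martin Grohe, and Wied Pakusa.
Choiceless Polynomial Time on structures with small Abelian colour classes.
In \emph{MFCS}, 2014.

\bibitem[Bab81]{Bab81}
L\'aszl\'o Babai.
Moderately exponential bound for graph isomorphism.
In \emph{FCT}, pages 34--50, 1981.

\bibitem[Bab16]{Bab16}
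L\'aszl\'o Babai.
Graph isomorphism in quasipolynomial time.
In \emph{STOC}, pages 684--697, 2016.

\bibitem[BGS99]{BGS99}
Andreas Blass, Yuri Gurevich, and Saharon Shelah.
Choiceless polynomial time.
\emph{Annals of Pure and Applied Logic}, 100:141--187, 1999.

\bibitem[CFI92]{CFI92}
Jin-yi Cai, Martin F\"urer, and Neil Immerman.
An optimal lower bound on the number of variables for graph identification.
\emph{Combinatorica}, 12(4):389--410, 1992.

\bibitem[CG84]{CG84}
Derek G. Corneil and Mark K. Goldberg.
A non-factorial algorithm for canonical numbering of a graph.
\emph{Journal of Algorithms}, 5(3):345--362, 1984.

\bibitem[CP19]{CP19}
Gang Chen and Ilia Ponomarenko.
\emph{Lectures on Coherent Configurations}.
Central China Normal University Press, 2019.

\bibitem[DELLM22]{DELLM22}
Irit Dinur, Shai Evra, Ron Livne, Alexander Lubotzky, and Shahar Mozes.
Locally testable codes with constant rate, distance, and locality.
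In \emph{STOC}, 2022. arXiv:2111.04808.

\bibitem[DGKP25]{DGKP25}
Anuj Dawar, Erich Gr\"adel, Leon Kullmann, and Benedikt Pago.
Symmetric proofs in the ideal proof system.
In \emph{MFCS}, 2025.

\bibitem[DRR08]{DRR08}
Anuj Dawar, David Richerby, and Benjamin Rossman.
Choiceless polynomial time, counting and the Cai-F\"urer-Immerman graphs.
\emph{Annals of Pure and Applied Logic}, 152:31--50, 2008.

\bibitem[FHL80]{FHL80}
Merrick Furst, John Hopcroft, and Eugene Luks.
Polynomial-time algorithms for permutation groups.
In \emph{FOCS}, pages 36--41, 1980.

\bibitem[FKV21]{FKV21}
Frank Fuhlbr\"uck, Johannes K\"obler, and Oleg Verbitsky.
Identifiability of graphs with small color classes by the Weisfeiler-Leman algorithm.
\emph{SIAM Journal on Discrete Mathematics}, 35(3):1792--1853, 2021.

\bibitem[Gol83]{Gol83}
Mark K. Goldberg.
A nonfactorial algorithm for testing isomorphism of two graphs.
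\emph{Discrete Applied Mathematics}, 6(3):229--236, 1983.

\bibitem[GPSK15]{GPSK15}
Erich Gr\"adel, Wied Pakusa, Svenja Schalth\"ofer, and {\L}ukasz Kaiser.
Characterising Choiceless Polynomial Time with first-order interpretations.
In \emph{LICS}, 2015.

\bibitem[GSW21]{GSW21}
Martin Grohe, Pascal Schweitzer, and Daniel Wiebking.
Deep Weisfeiler Leman.
In \emph{SODA}, pages 2600--2614, 2021. arXiv:2003.10935.

\bibitem[HL22]{HL22}
Max Hopkins and Ting-Chun Lin.
Explicit lower bounds against $\Omega(n)$-rounds of sum-of-squares.
In \emph{FOCS}, 2022. arXiv:2204.11469.

\bibitem[KKL16]{KKL16}
Tali Kaufman, David Kazhdan, and Alexander Lubotzky.
Isoperimetric inequalities for Ramanujan complexes and topological expanders.
\emph{Geometric and Functional Analysis}, 26:250--287, 2016.

\bibitem[KN24]{KN24}
Sandra Kiefer and Daniel Neuen.
Bounding the Weisfeiler-Leman dimension via a depth analysis of I/R-trees.
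In \emph{LICS}, pages 50:1--50:14, 2024.

\bibitem[LPS88]{LPS88}
Alexander Lubotzky, Ralph Phillips, and Peter Sarnak.
Ramanujan graphs.
\emph{Combinatorica}, 8(3):261--277, 1988.

\bibitem[LS21]{LS21}
Moritz Lichter and Pascal Schweitzer.
Canonization for bounded and dihedral color classes in Choiceless Polynomial Time.
In \emph{CSL}, 2021. arXiv:2010.12182.

\bibitem[LZ22]{LZ22}
Anthony Leverrier and Gilles Z\'emor.
Decoding quantum Tanner codes.
arXiv:2208.05537, 2022.

\bibitem[NS18]{NS18}
Daniel Neuen and Pascal Schweitzer.
An exponential lower bound for individualization-refinement algorithms for graph isomorphism.
In \emph{STOC}, 2018.

\bibitem[Ope26]{Ope26}
OpenAI.
Choiceless polynomial time with counting does not capture polynomial time.
Preprint, September 23, 2026. \url{https://github.com/openai/math}.

\bibitem[Ott97]{Ott97}
Martin Otto.
\emph{Bounded Variable Logics and Counting}, volume 9 of \emph{Lecture Notes in Logic}.
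Springer, 1997.

\bibitem[Pag23]{Pag23}
Benedikt Pago.
Lower bounds for Choiceless Polynomial Time via symmetric XOR-circuits.
In \emph{MFCS}, 2023. arXiv:2302.05426.

\bibitem[PK22]{PK22}
Pavel Panteleev and Gleb Kalachev.
Asymptotically good quantum and locally testable classical LDPC codes.
In \emph{STOC}, 2022.

\bibitem[Ros10]{Ros10}
Benjamin Rossman.
Choiceless computation and symmetry.
In \emph{Fields of Logic and Computation}, volume 6300 of \emph{Lecture Notes in Computer Science}, pages 565--580. Springer, 2010.

\bibitem[SS24]{SS24}
Thomas Schneider and Pascal Schweitzer.
An upper bound on the Weisfeiler-Leman dimension.
arXiv preprint, March 2024.

\end{thebibliography}

\end{document}
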